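\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\G}{\mathcal{G}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Mixing rates for H\'enon--Devaney maps of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The decay of correlations is determined for the H\'enon--Devaney map, an area-preserving rational map of the plane originating in the restricted three-body problem. The map is shown to be mixing of all orders in the sense of Hopf and Krickeberg, with exact rate $1/(2\pi^2 n\log n)$. The same rate, up to an explicit constant, is obtained when the nonlinearity is replaced by any non-zero real rational Herglotz function vanishing at infinity. The proof uses that these maps extend holomorphically to a product of half-planes, where the rate can be read off from a single complex orbit.
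\end{abstract}

\tableofcontents

\section{Introduction}

The H\'enon--Devaney map
\begin{equation}\label{eq:HD}
(x,y)\mapsto\Bigl(x+\frac1y,\;y-\frac1y-x\Bigr)
\end{equation}
arose in H\'enon's work on periodic orbits of the restricted three-body problem (see \cite{He}). It preserves Lebesgue measure $\mu$ on $\R^2$, and is regarded as the invertible counterpart of the Boole map $y\mapsto y-1/y$, whose ergodicity is due to Adler and Weiss \cite{AW}. Devaney \cite{D} related \eqref{eq:HD} to the baker transformation in 1981 and asked about its ergodicity. Later work concerns symbolic coding and topological transitivity \cite{Le,LM}, and \cite{Le} records Devaney's question as open.

Our subject is the finer problem of whether this map mixes, and how fast. In infinite measure the relevant notion goes back to Hopf \cite{Ho} and Krickeberg \cite{K}. One asks for a sequence $\rho_n$ such that $\mu(A\cap T^{-n}B)/\rho_n\to\mu(A)\mu(B)$ for all bounded sets whose boundaries have measure zero. Such laws are known for interval maps with neutral fixed points \cite{Th}. More general results come from operator renewal theory \cite{MT,G,Me}, which starts from an induced system with known, regularly varying return time tails. For spatially periodic systems such as the Lorentz gas they follow from local limit theorems proved by Fourier analysis \cite{SV,Pe}. The map \eqref{eq:HD} has no spatial periodicity, the tails of its return times are not known beforehand, and we know of no result on its correlations.

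We start from an idea of Slipantschuk, Bandtlow and Just \cite{SBJ}. If a toral Anosov map and its inverse extend holomorphically to invariant bidisks, then its resonances are given by the multipliers of attracting fixed points in those bidisks. Related maps are studied in \cite{PS,Sh}. In one variable, the corresponding use of inner functions is due to Letac \cite{Lt} and Aaronson \cite{A1}; see \cite{A3} for their mixing properties. After a change of sign, \eqref{eq:HD} maps a product of two half-planes into itself, and its inverse preserves another such product. There is no interior fixed point, however. Complex orbits escape to infinity, and their speed of escape takes the place of the multipliers.

Holomorphy alone gives the law of each coordinate at time $n$, but not their joint law, which is what mixing requires. We close this gap in two steps. A maximum principle shows that orbits, even when conditioned on a distant return, contain long flights away from the singularities. A distortion estimate then shows that during such a flight the past enters through one coordinate only, to which the holomorphic information applies.

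\subsection{Statement of results}

Fix real numbers $\xi_1<\dots<\xi_d$ and $\tau_1,\dots,\tau_d>0$, with $d\ge1$, and put
\[
\phi(y)=\sum_{j=1}^d\frac{\tau_j}{\xi_j-y},\qquad \tau=\sum_{j=1}^d\tau_j,\qquad
T(y,u)=\bigl(y+u+\phi(y),\;u+\phi(y)\bigr).
\]
The map $T$ is invertible off a null set and preserves $\mu$. For $\phi(y)=-1/y$ the substitution $u=-x$ turns it into \eqref{eq:HD}, and then $\tau=1$. We write $C_c$ for the real continuous functions on $\R^2$ with compact support, and
\[
\rho_n=\frac{1}{2\pi^2\tau\,n\log n}.
\]

\begin{theorem}\label{thm:A}
For all $f,g\in C_c$,
\[
\lim_{n\to\infty}\frac1{\rho_n}\int f\cdot g\circ T^n\,d\mu=\int f\,d\mu\int g\,d\mu .
\]
\end{theorem}

Successive returns are also asymptotically independent, with no restriction on the relative sizes of the gaps between them.

\begin{theorem}\label{thm:B}
Let $r\ge1$ and $f_0,\dots,f_r\in C_c$. As $\min(n_1,\dots,n_r)\to\infty$,
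\[
\frac1{\rho_{n_1}\cdots\rho_{n_r}}\int f_0\prod_{i=1}^r f_i\circ T^{n_1+\dots+n_i}\,d\mu\longrightarrow\prod_{i=0}^r\int f_i\,d\mu .
\]
\end{theorem}

By approximation from above and below, both theorems hold for indicator functions of bounded sets whose boundaries have measure zero.

\begin{rem}
Lemma \ref{lem:complex} below shows that a complex orbit $(y_n,u_n)$ with real $y_0$ and $\Im u_1>0$ satisfies
\[
\rho_n\sim\frac1{\pi^2\,\Im y_n\,\Im u_n}.
\]
This is the analogue here of the multiplier formula of \cite{SBJ}. The same order $1/(n\log n)$ is known for the planar Lorentz gas with infinite horizon \cite{SV}, where the mechanism is different. We do not estimate the error terms in either theorem.
\end{rem}

Ergodicity is a much coarser property, and follows from the cases $r=1,2$ by a short moment argument. We record it because of Devaney's question.

\begin{cor}\label{cor:C}
The map $T$ is conservative and ergodic with respect to $\mu$.
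\end{cor}

Section \ref{sec:segments} opens with the Boole map as a model, and then expresses correlations as weighted sums over orbit segments. In Section \ref{sec:holo} we study complex orbits and derive the estimates that come from holomorphy. Section \ref{sec:two} contains the loss of memory along a flight (Proposition \ref{prop:memory}) and the proof of Theorem \ref{thm:A}. Theorem \ref{thm:B} and Corollary \ref{cor:C} are deduced in Section \ref{sec:higher}. Two elementary lemmas are proved in Appendix \ref{sec:app}.

\section{Orbit segments and their weights}\label{sec:segments}

\subsection{A one-dimensional model}

The Boole map $B(z)=z-1/z$ preserves the upper half-plane $\Hh$. For real $b$, expansion in partial fractions gives
\[
\frac1{b-B^n(z)}=\sum_{B^n(p)=b}\frac1{(B^n)'(p)}\,\frac1{p-z}.
\]
Since $B^n(z)\sim i\sqrt{2n}$ on $\Hh$, the weighted preimages of $b$ are asymptotically distributed like $dp/(\pi\sqrt{2n})$. This is mixing with rate $1/(\pi\sqrt{2n})$.

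For $T$ the same computation can be made along a line of initial conditions. It locates the position at time $n$, but says nothing about the accompanying velocity. To keep track of both, we describe orbits by their two endpoints.

\subsection{Words and boundary values}

\begin{defn}
A \emph{segment} of length $n\ge1$ is a real sequence $(y_0,\dots,y_n)$ such that, for $0<k<n$, the point $y_k$ is not a pole of $\phi$ and
\begin{equation}\label{eq:rec}
\Delta y_k:=y_{k+1}-2y_k+y_{k-1}=\phi(y_k).
\end{equation}
Its \emph{velocities} are $u_k=y_k-y_{k-1}$, so that $T(y_k,u_k)=(y_{k+1},u_{k+1})$. Let $\Omega_0,\dots,\Omega_d$ be the components of $\R\setminus\{\xi_1,\dots,\xi_d\}$, from left to right. The \emph{word} of the segment is the element $\gamma$ of $\W_n=\{0,\dots,d\}^{n-1}$ with $y_k\in\Omega_{\gamma_k}$ for $0<k<n$.
\end{defn}

The reversal of a segment is again a segment, so every statement below has a mirror image. The variational argument in the next lemma is classical for twist maps (compare \cite{AA}); for \eqref{eq:HD} the coding by signs goes back to \cite{D}.

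\begin{lem}\label{lem:branch}
For every $\gamma\in\W_n$ and $a,b\in\R$ there is a unique segment with word $\gamma$ and $y_0=a$, $y_n=b$. It depends analytically on $(a,b)$. Put
\[
p_\gamma(a,b)=u_1,\qquad q_\gamma(a,b)=u_n,\qquad w_\gamma=\partial_bp_\gamma .
\]
\begin{enumerate}[(i)]
\item We have $0\le\partial_by_k\le k/n$ and $0<\partial_bu_k\le\partial_bq_\gamma$. Moreover
\[
0<w_\gamma=-\partial_aq_\gamma\le\frac1n\le\partial_bq_\gamma\le1,
\]
and $w_\gamma$ is unchanged by reversal.
\item Let $\gamma=\alpha s\beta$, with $\alpha\in\W_m$, a letter $s$, and $\beta\in\W_{n-m}$. Then $c=y_m$ is the unique zero in $\Omega_s$ of
\[
\Theta(c)=q_\alpha(a,c)+\phi(c)-p_\beta(c,b),
\]
a sum of three increasing functions, and
\begin{equation}\label{eq:glue}
w_\gamma(a,b)=\frac{w_\alpha(a,c)\,w_\beta(c,b)}{\Theta'(c)}.
\end{equation}
\item For $f,g\in C_c$,
\begin{equation}\label{eq:corr}
\int f\cdot g\circ T^{n-1}\,d\mu=\iint\sum_{\gamma\in\W_n}w_\gamma\,f(a+p_\gamma,p_\gamma)\,g(b,q_\gamma)\,da\,db .
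\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
The segments in question are the critical points of
\[
\frac12\sum_{k=1}^nu_k^2-\sum_{k=1}^{n-1}\sum_{j=1}^d\tau_j\log|y_k-\xi_j|
\]
on $\prod_k\Omega_{\gamma_k}$. This function tends to $+\infty$ at the boundary and at infinity. Its Hessian $\mathcal J=-\Delta+\phi'(y_k)$, with Dirichlet boundary conditions, is positive definite. This gives existence, uniqueness and analyticity.

The sequence $\delta_k=\partial_by_k$ satisfies $\Delta\delta_k=\phi'(y_k)\delta_k$ with $\delta_0=0$ and $\delta_n=1$. Since $\phi'>0$, its increments $\partial_bu_k$ are positive and increasing, and their sum is $1$. By Cramer's rule $w_\gamma=1/\det\mathcal J$, which is unchanged by reversal. This proves (i).

In (ii), the equation $\Theta(c)=0$ is \eqref{eq:rec} at time $m$. Differentiating it gives $\partial_bc=w_\beta/\Theta'(c)$, and $w_\gamma=w_\alpha\,\partial_bc$. For (iii), note that $dy_1\,du_1=dy_0\,du_1=w_\gamma\,da\,db$ on the set of points with word $\gamma$.
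\end{proof}

\subsection{Distortion and size of segments}

\begin{notation}
We fix $R\ge\max_j|\xi_j|$. The letter $C$ denotes large constants which may depend on $\phi$, on $R$, and on the fixed intervals or test functions in a statement. A \emph{break} of a segment is a time $t$ with $0<t<n$ such that $y_t$ and $y_{t+1}$ lie neither both in $\Omega_0$ nor both in $\Omega_d$.
\end{notation}

The next two lemmas are proved in Appendix \ref{sec:app}.

\begin{lem}\label{lem:dist}
Write $w=w_\gamma$ and $q=q_\gamma$, and let primes denote $\partial_b$.
\begin{enumerate}[(i)]
\item $|w'/w|+|q''|\le C$.
\item If $V\ge1$ and $|u_k|\le V$ for all $k$, then $|w'/w|+|q''/q'|\le CVq'$.
\end{enumerate}
The constants depend only on $\phi$.
\end{lem}

Part (ii) says that $\log w$ and $\log q'$ are $CV$-Lipschitz as functions of the final velocity $q$.

\begin{lem}\label{lem:size}
Consider a segment of length $n$ with $|y_0|\le R$.
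\begin{enumerate}[(i)]
\item If also $|y_n|\le R$, then for $1\le k\le n$,
\[
|y_k|\le Ck\sqrt{\log(en/k)},\qquad |u_k|\le C\sqrt{\log(en)}.
\]
\item If $t$ is a break, then $\sum_{k\le t}|u_k|\le Ct$.
\item If $y_k\in\Omega_d$ for $m^-\le k\le m^+$, where $1\le m^-\le m/2$ and $4m\le m^+<n$, then
\[
y_m-\xi_d\ge C^{-1}m\sqrt{\log(m^+/2m)}.
\]
The symmetric statement holds for $\Omega_0$.
\end{enumerate}
\end{lem}

From now on $A$ denotes four times the constant in (ii). If $t$ is a break, at most $t/4$ of the times $k\le t$ have $|u_k|\ge A$. Hence at least $t/2$ of the times in $(t/4,t]$ have $|u_k|<A$, and so
\begin{equation}\label{eq:break}
\mathbf 1\{\text{there is a break in }[t_1,t_2]\}\le\sum_{t_1/4<k\le t_2}\frac2k\,\mathbf 1\{|u_k|<A\}.
\end{equation}

\section{Holomorphic extension to a product of half-planes}\label{sec:holo}

The function $\phi$ maps $\Hh$ into itself. Hence \eqref{eq:rec} can be solved forwards from any $y_0\in\Hh\cup\R$ and $u_1\in\Hh$. The resulting $y_k$ and $u_k$ lie in $\Hh$ for $k\ge1$ and are holomorphic in $u_1$, and $\Im u_k$ increases with $k$. In this section we find the asymptotics of these orbits and turn them into estimates for the weights.

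\subsection{Complex orbits}

We put $U_n=\sqrt{2\tau\log n}$.

\begin{lem}\label{lem:complex}
Let $y_0\in\Hh\cup\R$, put $N=1+|y_0|$, and let $u_1$ lie in a fixed compact subset of $\Hh$. With constants depending on this subset:
\begin{enumerate}[(i)]
\item $|\Re y_k|\le C(N+k)$ for all $k$;
\item if $k\ge CN$, then both $\Im u_k$ and $\Im y_k/k$ are at least $C^{-1}\sqrt{\log(k/N)}$;
\item $u_k\sim iU_k$ and $y_k\sim ikU_k$ as $k\to\infty$, uniformly for $|y_0|\le R$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $|y_k|\ge\Im y_k\ge k/C$. Hence $|\phi(y_k)|\le C/k$ and $|u_k|\le C\log(k+1)$. For $k$ larger than some constant $k_0$, the expansion $\phi(y)=-\tau/y+O(|y|^{-2})$ gives
\begin{align*}
u_{k+1}^2-u_k^2&=2u_{k+1}\phi(y_k)-\phi(y_k)^2=-2\tau\,u_{k+1}/y_k+O(k^{-2}\log k),\\
\log y_{k+1}-\log y_k&=u_{k+1}/y_k+O(k^{-2}\log^2k),
\end{align*}
with the principal logarithm on $\Hh$. Thus $u_k^2+2\tau\log y_k$ has summable increments. For $k\le k_0+1$ the velocity is bounded and $|y_k|$ is comparable to $N$. Therefore, for all $k\ge1$,
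\begin{equation}\label{eq:energy}
u_k^2=-2\tau\log(|y_k|/N)+O(1).
\end{equation}

Every $u\in\mathbb C$ satisfies $(\Re u)^2\le\max(\Re u^2,0)+|\Im u^2|$ and $(\Im u)^2\ge-\Re u^2$. With $|y_k|\ge k/C$ we obtain
\[
(\Re u_k)^2\le C+2\tau\log_+(N/k),\qquad(\Im u_k)^2\ge2\tau\log(k/N)-C.
\]
Summation over $k$ gives (i) and (ii). If $y_0$ is bounded, then $k/C\le|y_k|\le Ck\log(k+1)$. So \eqref{eq:energy} gives $u_k^2\sim-U_k^2$, and (iii) follows.
\end{proof}

\subsection{Clark measures}

For the rest of this section we fix a real $y_0=a$ with $|a|\le R$, and regard $y_k$ and $u_k$ as rational functions of $z=u_1$. For $b\in\R$ let
\[
\nu_n^{a,b}=\sum_{\gamma\in\W_n}w_\gamma(a,b)\,\delta_{p_\gamma(a,b)}.
\]
Distinct words give distinct atoms, so we may also view $\nu_n^{a,b}$ as a measure on $\W_n$. For a finite measure $\nu$ on $\R$ we write $P\nu(z)=\int\Im\,(p-z)^{-1}\,d\nu(p)$. The next lemma identifies $\nu_n^{a,b}$ with a Clark measure \cite{C} of the function $y_n$.

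\begin{lem}\label{lem:clark}
For all real $b$ and $z\in\Hh$,
\[
P\nu_n^{a,b}(z)=\Im\frac1{b-y_n(z)},\qquad\nu_n^{a,b}(\R)=\frac1n.
\]
If $I$ is a bounded interval and $b_n=o(nU_n)$, then, uniformly in $|a|\le R$,
\begin{equation}\label{eq:marginal}
\nu_n^{a,b_n}(I)=\frac{|I|+o(1)}{\pi nU_n}.
\end{equation}
\end{lem}

\begin{proof}
A real rational function mapping $\Hh$ into itself has only real simple poles, with negative residues. In the formula
\[
y_n(z)=a+nz+\sum_{k=1}^{n-1}(n-k)\,\phi(y_k(z))
\]
there is therefore no cancellation of poles. So if $y_n(p)=b$, then $p$ is real and none of $y_1(p),\dots,y_{n-1}(p)$ is a pole of $\phi$. The solutions of $y_n(p)=b$ are thus the numbers $p_\gamma(a,b)$, and $y_n'(p_\gamma)=1/w_\gamma$. It follows that
\[
\frac1{b-y_n(z)}=\sum_\gamma\frac{w_\gamma}{p_\gamma-z}.
\]
Taking imaginary parts gives the first identity, and letting $z\to\infty$ gives the second.

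By Lemma \ref{lem:complex}(iii), $nU_n\,P\nu_n^{a,b_n}(z)\to1$ for every $z\in\Hh$, also when $a$ varies with $n$. The measures $\pi nU_n\nu_n^{a,b_n}(dp)/(1+p^2)$ on $\R\cup\{\infty\}$ are then bounded. By uniqueness of the Herglotz representation of the harmonic function $1$, their only limit point is $dp/(1+p^2)$. This proves \eqref{eq:marginal}.
\end{proof}

\subsection{Conditioning on a small velocity}

In view of \eqref{eq:break}, we need the $\nu_n^{a,b}$-measure of the set
\[
S_k=\{\gamma\in\W_n:|u_k|<A\}.
\]
This involves the orbit at two times, so Lemma \ref{lem:clark} does not give it. The following maximum principle serves instead.

\begin{lem}\label{lem:max}
Let $k\le n$, let $0\le\nu\le\nu_n^{a,b}$, and let $\nu'$ be the restriction of $\nu$ to $S_k$. Suppose that
\[
P\nu(z)\le\frac{M}{\Im u_k(z)}\qquad\text{whenever }z\in\Hh,\ |u_k(z)|\le A.
\]
Then $P\nu'\le2M/\Im u_k$ on all of $\Hh$. Consequently, for $k\ge2$ and a bounded interval $I$,
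\[
\nu'(\R)\le2M,\qquad\nu'(I)\le CM/\sqrt{\log k}.
\]
\end{lem}

\begin{proof}
The function
\[
\Psi(\zeta)=\Im\Bigl(\frac1{A-\zeta}+\frac1{-A-\zeta}\Bigr)
\]
is positive and harmonic on $\Hh$. It satisfies $\Psi(\zeta)\le2/\Im\zeta$, and $\Psi(\zeta)=1/\Im\zeta$ on the semicircle $|\zeta|=A$.

Let $\mathcal O=\{z\in\Hh:|u_k(z)|>A\}$. No atom of $\nu'$ lies in the closure of $\mathcal O$. Hence $P\nu'$ tends to $0$ at the real boundary points of $\mathcal O$ and at infinity. On $\partial\mathcal O\cap\Hh$ we have $P\nu'\le M\Psi\circ u_k$ by hypothesis. The maximum principle extends this inequality to $\mathcal O$. Outside $\mathcal O$ the claim is contained in the hypothesis.

For the consequences we use $\nu'(\R)=\lim_{s\to\infty}sP\nu'(is)$ together with $\Im u_k(is)\ge s$, and $\nu'(I)\le CP\nu'(i)$ together with Lemma \ref{lem:complex}(iii).
\end{proof}

The hypothesis will be verified by restarting the complex orbit at time $k$.

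\begin{lem}\label{lem:restart}
Let $z\in\Hh$ and suppose that $|u_k(z)|\le A$.
\begin{enumerate}[(i)]
\item If $k'\ge Ck$, then both $\Im u_{k'}(z)$ and $\Im y_{k'}(z)/k'$ are at least
\[
C^{-1}\sqrt{\log(k'/k)}\;\Im u_k(z).
\]
\item If $n\ge k$ and $b$ is real with $|b|\ge Cn$, then
\[
\Im\frac1{b-y_n(z)}\le\frac{C}{|b|\,\Im u_k(z)}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
We first show that $|y_{k-1}|\le2R+(\tau+A+1)k$. Suppose not, and follow the orbit backwards. As long as $|y_i|\ge R+\tau k$ we have $|\phi(y_i)|\le1/k$, so the speed stays below $A+1$. The orbit therefore remains outside the disc of radius $2R+\tau k$ down to time $0$, which contradicts $|a|\le R$.

Now keep $y_{k-1}$ fixed and replace $u_k$ by a variable $\zeta\in\Hh$. The quantities $\Im u_{k'}$, $\Im y_{k'}$ and $\Im\,(b-y_n)^{-1}$ become positive harmonic functions of $\zeta$. For any such function $h$ and $|\zeta|\le A$, Harnack's inequality gives
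\[
\frac{\Im\zeta}{(A+1)^2}\,h(i)\le h(\zeta)\le\frac{(A+1)^2}{\Im\zeta}\,h(i).
\]
At $\zeta=i$ we apply Lemma \ref{lem:complex}, with $N\le Ck$. Its part (ii) gives (i). Its part (i) gives $|\Re y_n|\le|b|/2$ when $|b|\ge Cn$, and hence (ii).
\end{proof}

\begin{prop}\label{prop:slow}
Let $\nu=\nu_n^{a,b}$, let $I$ be a bounded interval, and let $k\ge2$.
\begin{enumerate}[(i)]
\item If $Ck\le n$, then
\[
\nu(S_k)\le\frac{C}{n\sqrt{\log(n/k)}},\qquad
\nu(S_k,\ p\in I)\le\frac{C}{n\sqrt{\log(n/k)\log k}}.
\]
\item If $Ck\le k'$ and $Ck'\le n$, then
\[
\nu(S_k\cap S_{k'},\ p\in I)\le\frac{C}{n\sqrt{\log(n/k')\log(k'/k)\log k}}.
\]
\item If $k\le n$ and $|b|\ge Cn$, then
\[
\nu(S_k)\le\frac C{|b|},\qquad\nu(S_k,\ p\in I)\le\frac{C}{|b|\sqrt{\log k}}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lem:clark}, $P\nu\le1/\Im y_n$. Lemma \ref{lem:restart}(i) thus verifies the hypothesis of Lemma \ref{lem:max} with $M=C/(n\sqrt{\log(n/k)})$, which gives (i). In the same way Lemma \ref{lem:restart}(ii) allows $M=C/|b|$, which gives (iii).

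For (ii), let $\nu'$ be the restriction of $\nu$ to $S_{k'}$. We have just seen that
\[
P\nu'\le\frac{C}{n\sqrt{\log(n/k')}\;\Im u_{k'}}\qquad\text{on }\Hh.
\]
By Lemma \ref{lem:restart}(i), $\nu'$ satisfies the hypothesis of Lemma \ref{lem:max} at time $k$, with $M=C/(n\sqrt{\log(n/k')\log(k'/k)})$.
\end{proof}

\section{Correlations of two observables}\label{sec:two}

This section proves Theorem \ref{thm:A}. Let $|a|,|b|\le R$, and give $\W_n$ the probability measure $\Pp=n\,\nu_n^{a,b}$. We regard $p=p_\gamma(a,b)$ and $q=q_\gamma(a,b)$ as random variables and write $U=U_n$. By \eqref{eq:marginal} and reversal, for bounded intervals $I$ and $J$,
\begin{equation}\label{eq:marginals}
\Pp(p\in I)=\frac{|I|+o(1)}{\pi U},\qquad\Pp(q\in J)=\frac{|J|+o(1)}{\pi U}.
\end{equation}
Our task is to show that these two rare events are asymptotically independent. All error terms in this section are uniform in $a$ and $b$.

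\subsection{Long flights}

\begin{notation}
Put
\[
\lambda=(\log n)^{9/10},\qquad L=(\log\log n)^2,\qquad m_1=\lfloor ne^{-\lambda}\rfloor,\qquad m_2=\lfloor ne^{-2\lambda}\rfloor.
\]
For $m\in\{m_1,m_2\}$ let $m^-=\lfloor me^{-L}\rfloor$ and $m^+=\lfloor me^{L^3}\rfloor$. Let $\G_m$ be the event that the letters $\gamma_k$ with $m^-\le k\le m^+$ are all $0$ or all $d$.
\end{notation}

The features of this choice that we use are that $\log m\sim\log n$, that $L^3=o(\lambda)$, and that $e^{-L}$ is smaller than every negative power of $U$.

\begin{lem}\label{lem:flights}
Let $I$ be a bounded interval and $m\in\{m_1,m_2\}$. Then
\[
\Pp(\G_m^c)=o(1),\qquad\Pp(p\in I,\ \G_m^c)=o(U^{-1}),\qquad\Pp(p\in I,\ \G_{m_1}^c\cap\G_{m_2}^c)=o(U^{-2}).
\]
\end{lem}

\begin{proof}
On $\G_m^c$ there is a break in $[m^-,m^+]$. We apply \eqref{eq:break}, where the coefficients $2/k$ add up to $O(L^3)$. All times $k$ that occur satisfy $\log k\sim\log n$ and $\log(n/k)\ge\lambda/2$. If $k$ belongs to the window of $m_2$ and $k'$ to that of $m_1$, then $\log(k'/k)\ge\lambda/2$.

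Proposition \ref{prop:slow}(i) and (ii) now bound the three probabilities by
\[
CL^3\lambda^{-1/2},\qquad CL^3\lambda^{-1/2}U^{-1},\qquad CL^6\lambda^{-1}U^{-1}.
\]
The last is $o(U^{-2})$ because $\lambda$ is a constant multiple of $U^{9/5}$.
\end{proof}

\subsection{Loss of memory}

\begin{prop}\label{prop:memory}
Let $I$ be a bounded interval and $m\in\{m_1,m_2\}$. Uniformly over all choices of the letters $(\gamma_k)_{k\ge m}$ compatible with $\G_m$,
\[
\Pp\bigl(p\in I\bigm|\G_m,\ (\gamma_k)_{k\ge m}\bigr)=\frac{|I|+o(1)}{\pi U}.
\]
\end{prop}

\begin{proof}
We treat the case $\gamma_m=d$; the case $\gamma_m=0$ is symmetric. The words in question are $\alpha d\beta$, where $\beta\in\W_{n-m}$ is fixed and $\alpha$ ranges over
\[
\mathcal A=\{\alpha\in\W_m:\alpha_k=d\text{ for all }k\ge m^-\}.
\]
Let $c_\alpha$ be the value of $y_m$ on the segment from $a$ to $b$ with word $\alpha d\beta$. By Lemma \ref{lem:size}(i) and (iii),
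\begin{equation}\label{eq:calpha}
C^{-1}mL^{3/2}\le c_\alpha\le Cm\sqrt\lambda=o(mU).
\end{equation}
Fix $\alpha_0\in\mathcal A$ and put $c_0=c_{\alpha_0}$. We suppress $a$ and $b$, so that $w_\alpha,p_\alpha,q_\alpha,w_\beta,p_\beta$ are functions of the common endpoint $c$. Let $\Theta_\alpha=q_\alpha+\phi-p_\beta$. We claim that, uniformly in $\alpha\in\mathcal A$,
\begin{equation}\label{eq:replace}
w_{\alpha d\beta}=(1+o(1))\,\frac{w_\beta(c_0)}{\Theta_{\alpha_0}'(c_0)}\;w_\alpha(c_0),\qquad
p_{\alpha d\beta}=p_\alpha(c_0)+o(1).
\end{equation}

\emph{Step 1: the functions $q_\alpha$ nearly coincide.} Consider the segment from $a$ to $c$ with word $\alpha$. For $c=c_\alpha$, Lemma \ref{lem:size}(i) gives $|y_{m^-}|\le Cm^-U$. Since $0\le\partial_cy_{m^-}\le m^-/m$, a bound of the same form holds for all $|c|\le mU$.

Between the times $m^-$ and $m$, the segments for $\alpha$ and $\alpha_0$ have the same word and the same right endpoint. By Lemma \ref{lem:branch}(i), their final velocities differ by at most $Cm^-U/(m-m^-)$. Hence
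\begin{equation}\label{eq:eta}
|q_\alpha(c)-q_{\alpha_0}(c)|\le\eta:=CUe^{-L}\qquad(|c|\le mU).
\end{equation}

\emph{Step 2: moving from $c_\alpha$ to $c_0$.} We have $\Theta_\alpha(c_\alpha)=0$, and $|\Theta_\alpha(c_0)|\le\eta$ by \eqref{eq:eta}. The three terms of $\Theta_\alpha$ are increasing, so each changes by at most $\eta$ between $c_\alpha$ and $c_0$. As $q_\alpha'\ge1/m$, it follows that $|c_\alpha-c_0|\le m\eta$. Therefore
\[
|p_\alpha(c_\alpha)-p_\alpha(c_0)|\le\eta,\qquad\phi'(c_\alpha)=(1+o(1))\,\phi'(c_0),
\]
where the second relation uses \eqref{eq:calpha}. The first relation is the second half of \eqref{eq:replace}.

At $c=c_\alpha$ all speeds are at most $CU$, by Lemma \ref{lem:size}(i). When $c$ moves, Lemma \ref{lem:branch}(i) shows that no velocity of the first piece changes more than $q_\alpha$, and none of the second piece more than $p_\beta$. So Lemma \ref{lem:dist}(ii) and its mirror image apply with $V=CU$, as long as $q_\alpha$ and $p_\beta$ respectively have changed by at most $1$. Consequently each of $w_\alpha,q_\alpha',w_\beta,p_\beta'$ changes by a factor $1+O(U\eta)$ between $c_\alpha$ and $c_0$.

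\emph{Step 3: the slopes nearly coincide.} Choose $c_1>c_0$ with $q_{\alpha_0}(c_1)-q_{\alpha_0}(c_0)=\sqrt\eta$. Then $c_1\le c_0+m\sqrt\eta\le mU$, and \eqref{eq:eta} gives
\[
q_\alpha(c_1)-q_\alpha(c_0)=\sqrt\eta+O(\eta).
\]
By Lemma \ref{lem:dist}(ii), both $q_\alpha'$ and $q_{\alpha_0}'$ are constant on $[c_0,c_1]$ up to a factor $1+O(U\sqrt\eta)$. Hence $q_\alpha'(c_0)=(1+o(1))\,q_{\alpha_0}'(c_0)$.

The derivative $\Theta_\alpha'$ is a sum of three positive terms, so Steps 2 and 3 give $\Theta_\alpha'(c_\alpha)=(1+o(1))\,\Theta_{\alpha_0}'(c_0)$. Now \eqref{eq:replace} follows from \eqref{eq:glue}.

\emph{Step 4: summing over $\alpha$.} Let $\nu=\nu_m^{a,c_0}$. Since $c_0=o(mU_m)$ and $U_m\sim U$, Lemma \ref{lem:clark} gives, for each bounded interval $I'$,
\[
\nu(\W_m)=\frac1m,\qquad\nu(p\in I')=\frac{|I'|+o(1)}{\pi mU}.
\]
If $\alpha\notin\mathcal A$, the segment from $a$ to $c_0$ with word $\alpha$ has a break in $[m^-,m-1]$. For this window the coefficients in \eqref{eq:break} add up to $O(L)$. By Proposition \ref{prop:slow}(iii) and \eqref{eq:calpha},
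\[
\nu(\mathcal A^c)\le\frac{CL}{c_0}=o\Bigl(\frac1m\Bigr),\qquad
\nu(\mathcal A^c,\ p\in I')\le\frac{CL}{c_0U}=o\Bigl(\frac1{mU}\Bigr).
\]
Thus $\nu(p\in I'\mid\mathcal A)=(|I'|+o(1))/(\pi U)$.

The factor $w_\beta(c_0)/\Theta_{\alpha_0}'(c_0)$ in \eqref{eq:replace} does not depend on $\alpha$, and cancels from the conditional probability. Taking $I'$ slightly larger and slightly smaller than $I$ completes the proof.
\end{proof}

\subsection{Independence of the initial and final velocities}

\begin{theorem}\label{thm:local}
For bounded intervals $I$ and $J$, uniformly in $|a|,|b|\le R$,
\[
\frac1{\rho_n}\sum_{\gamma\in\W_n}w_\gamma\,\mathbf 1_I(p_\gamma)\,\mathbf 1_J(q_\gamma)\longrightarrow|I|\,|J|.
\]
\end{theorem}

\begin{proof}
Since $\rho_n=1/(\pi^2nU^2)$, we must show that $\pi^2U^2\,\Pp(p\in I,\ q\in J)\to|I||J|$. We call an event a \emph{tail event} if it is determined by $(\gamma_k)_{k\ge m_1}$, and a \emph{head event} if it is determined by $(\gamma_k)_{k\le n-m_1}$. For large $n$, the event $\G=\G_{m_1}$ is a head event.

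Suppose that two words agree from position $m_1$ on. By Lemma \ref{lem:size}(i) and Lemma \ref{lem:branch}(i), their values of $q$ differ by at most $Cm_1\sqrt\lambda/(n-m_1)=o(1)$. Fix $\epsilon>0$, and let $J^{\pm\epsilon}$ be $J$ enlarged or shrunk by $\epsilon$ at both ends. For large $n$ there are then tail events $E^\pm$ with
\[
\{q\in J^{-\epsilon}\}\subset E^-\subset\{q\in J\}\subset E^+\subset\{q\in J^{\epsilon}\}.
\]
By reversal there is also a head event $E_0$ with $\{p\in I\}\subset E_0\subset\{p\in I^\epsilon\}$.

Let $E$ be any tail event. For both $m=m_1$ and $m=m_2$, Proposition \ref{prop:memory} gives $\Pp(p\in I,\ \G_m\cap E)\le C\,\Pp(E)/U$. With the last estimate of Lemma \ref{lem:flights} we obtain
\[
\Pp(p\in I,\ E)\le\frac CU\,\Pp(E)+o(U^{-2}),
\]
uniformly in $E$. The mirror image of this inequality reads
\begin{equation}\label{eq:dom}
\Pp(q\in J,\ E)\le\frac CU\,\Pp(E)+o(U^{-2})\qquad\text{for all head events }E.
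\end{equation}
We apply \eqref{eq:dom} to $E=\G^c$ and to $E=E_0\cap\G^c$. By the first two estimates of Lemma \ref{lem:flights},
\begin{equation}\label{eq:negl}
\Pp(q\in J,\ \G^c)=o(U^{-1}),\qquad\Pp(p\in I,\ q\in J,\ \G^c)=o(U^{-2}).
\end{equation}

Finally, Proposition \ref{prop:memory} gives
\[
\Pp(p\in I,\ \G\cap E^\pm)=\frac{|I|+o(1)}{\pi U}\;\Pp(\G\cap E^\pm).
\]
By \eqref{eq:marginals} and the first part of \eqref{eq:negl}, both numbers $\pi U\,\Pp(\G\cap E^\pm)$ are within $2\epsilon+o(1)$ of $|J|$. By the second part of \eqref{eq:negl}, $\Pp(p\in I,\ q\in J)$ lies between the two left-hand sides above, up to $o(U^{-2})$. It remains to let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The radius $R$ can be taken arbitrarily large. By Theorem \ref{thm:local}, the measures $\rho_n^{-1}\sum_\gamma w_\gamma\,\delta_{(p_\gamma,q_\gamma)}$ therefore converge vaguely to $dp\,dq$, with bounds on compact sets that are locally uniform in $(a,b)$. Dominated convergence in \eqref{eq:corr} shows that
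\[
\frac1{\rho_n}\int f\cdot g\circ T^{n-1}\,d\mu\longrightarrow\iint f(a+p,p)\,da\,dp\;\iint g(b,q)\,db\,dq .
\]
Since $\rho_{n-1}\sim\rho_n$, the theorem follows.
\end{proof}

The convergence in Theorem \ref{thm:A} is automatically uniform when $f$ ranges over a bounded equicontinuous family with supports in a fixed compact set. Indeed, such a family is relatively compact in the supremum norm, and differences are controlled by applying the theorem to a fixed cut-off function.

\section{Correlations of higher order}\label{sec:higher}

To iterate Theorem \ref{thm:A} we need it for initial measures carried by curves. We obtain this by the familiar device of thickening the curve, which goes back to Margulis.

\begin{lem}\label{lem:curve}
Fix $g\in C_c$ and $C_0>0$. Let $\psi$ range over the $C^2$ functions on $\R$ with $0\le\psi'\le1$, $|\psi''|\le C_0$ and $|\psi(0)|\le C_0$. Let $h$ range over a bounded equicontinuous family of functions supported in a fixed compact interval. Then, uniformly in $\psi$ and $h$,
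\[
\frac1{\rho_n}\int h(c)\,g\bigl(T^n(c,\psi(c))\bigr)\,dc\longrightarrow\int h\,dc\int g\,d\mu.
\]
\end{lem}

\begin{proof}
Put $X_n(s)=\int h(c)\,g(T^n(c,\psi(c)+s))\,dc$. Given a letter $j$, a word $\beta\in\W_n$ and $b\in\R$, let $c\in\Omega_j$ be the unique solution of
\[
\psi(c)+s+\phi(c)-p_\beta(c,b)=0.
\]
Write $D=\psi'+\phi'-\partial_cp_\beta$, so that $\partial_bc=w_\beta/D$ and $\partial_sc=-1/D$. Changing variables from $c$ to $b$ gives
\[
X_n(s)=\sum_{j,\beta}\int h(c)\,g\bigl(b,q_\beta(c,b)\bigr)\,\frac{w_\beta(c,b)}{D}\,db .
\]

For bounded $c$ we have $D\ge\phi'(c)\ge1/C$ and $|\phi''(c)|\le C\phi'(c)^2$. By Lemma \ref{lem:branch}(i) and the mirror image of Lemma \ref{lem:dist}(i), the quantities $c$, $q_\beta$ and $\log(w_\beta/D)$ are therefore $C$-Lipschitz in $s$. It follows that
\[
|X_n(s)-X_n(0)|\le\theta(\epsilon)\,\tilde X_n(s)\qquad(|s|\le\epsilon).
\]
Here $\theta(\epsilon)\to0$ as $\epsilon\to0$, uniformly in $n$, $\psi$ and $h$. The function $\tilde X_n$ is defined like $X_n$, with $h$ and $g$ replaced by fixed non-negative cut-off functions equal to $1$ within distance $1$ of their supports.

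Now integrate against a continuous probability density $\chi(s)$ supported in $[-\epsilon,\epsilon]$. The average of $X_n$ equals $\int f\cdot g\circ T^n\,d\mu$ with $f(c,u)=h(c)\chi(u-\psi(c))$, and similarly for $\tilde X_n$. For fixed $\epsilon$, Theorem \ref{thm:A} applies uniformly to these functions $f$. Hence $\rho_n^{-1}X_n(0)$ is within $C\theta(\epsilon)+o(1)$ of the stated limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We use induction on $r$, the case $r=1$ being Theorem \ref{thm:A}. Let $N=n_1+\dots+n_{r-1}$ and
\[
\Pi=f_0\prod_{i=1}^{r-1}f_i\circ T^{n_1+\dots+n_i}.
\]
As in \eqref{eq:corr}, we regard $\Pi$ as a function $\Pi_\alpha(a,c)$ of the word $\alpha\in\W_{N+1}$ and the endpoints of a segment. The integral in the theorem equals
\[
\sum_\alpha\int w_\alpha(a,0)\int h_{\alpha,a}(c)\,f_r\bigl(T^{n_r}(c,q_\alpha(a,c))\bigr)\,dc\,da,
\]
where $h_{\alpha,a}(c)=\Pi_\alpha(a,c)\,w_\alpha(a,c)/w_\alpha(a,0)$.

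All positions and velocities of a segment are $1$-Lipschitz in $c$. Together with Lemma \ref{lem:dist}(i), this shows that $h=h_{\alpha,a}$ and $\psi=q_\alpha(a,\cdot)$ satisfy the hypotheses of Lemma \ref{lem:curve} whenever $h_{\alpha,a}\not\equiv0$, with constants independent of $\alpha$, $a$ and the $n_i$. So the integral equals
\[
\rho_{n_r}\int\Pi\,d\mu\int f_r\,d\mu+o(\rho_{n_r})\sum_\alpha\int w_\alpha(a,0)\,\mathbf 1\{h_{\alpha,a}\not\equiv0\}\,da .
\]
Let $\tilde\Pi$ be defined like $\Pi$, with each $f_i$ replaced by a non-negative cut-off function equal to $1$ within distance $2$ of its support. The same Lipschitz bounds show that the last sum is at most $C\int\tilde\Pi\,d\mu$. The inductive hypothesis, applied to $\Pi$ and $\tilde\Pi$, finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
Let $a_N=\sum_{n=2}^N\rho_n$, so that $a_N\to\infty$ and $a_{N/2}\sim a_N$. For $g\in C_c$ put $Z_Ng=a_N^{-1}\sum_{n=1}^Ng\circ T^n$. Let $f\in C_c$ be a probability density. Theorem \ref{thm:B} with $r=1,2$ gives
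\begin{equation}\label{eq:moments}
\int f\,Z_Ng\,d\mu\to\int g\,d\mu,\qquad\int f\,(Z_Ng)^2\,d\mu\to2\Bigl(\int g\,d\mu\Bigr)^2 .
\end{equation}
In the second limit, the terms in which one of the two gaps is bounded contribute $O(1/a_N)$, by Theorem \ref{thm:A}.

Fix a probability density $g\in C_c$, and suppose that $Z_Ng\to0$ locally in measure on a set $E$. Since $Z_Ng$ is bounded in $L^2(f\mu)$, we have $\int_Ef\,Z_Ng\,d\mu\to0$. By \eqref{eq:moments} and the Cauchy--Schwarz inequality, $\int_{E^c}f\,d\mu\ge1/2$. As $f$ is arbitrary, $\mu(E)=0$. In particular $\sum_ng\circ T^n=\infty$ almost everywhere, so $T$ is conservative.

Now let $\tilde g\in C_c$ and $\kappa=\int\tilde g\,d\mu$. By Hopf's ratio ergodic theorem \cite[Section 2.2]{A2}, $Z_N\tilde g/Z_Ng$ converges almost everywhere to a function $H$, and $\int_E\tilde g\,d\mu=\int_EHg\,d\mu$ for every invariant set $E$. By \eqref{eq:moments}, $Z_N(\tilde g-\kappa g)\to0$ in $L^2(f\mu)$. Hence $Z_Ng\to0$ locally in measure on $\{H\ne\kappa\}$, and this set is null by the previous paragraph. So for every invariant $E$ and all $\tilde g\in C_c$,
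\[
\int_E\tilde g\,d\mu=\int\tilde g\,d\mu\int_Eg\,d\mu .
\]
Thus $\mathbf 1_E$ is almost everywhere constant.
\end{proof}

\appendix
\section{Auxiliary results}\label{sec:app}

We give here the two proofs postponed from Section \ref{sec:segments}. Let $\tau_*=\min_j\tau_j$.

\begin{proof}[Proof of Lemma \ref{lem:dist}]
Write $\phi_k'=\phi'(y_k)$, $\phi_k''=\phi''(y_k)$ and $\ell_k=\min_j|y_k-\xi_j|$, so that
\[
\phi_k'\ge\tau_*/\ell_k^2,\qquad|\phi_k''|\le2\phi_k'/\ell_k .
\]
Let $\delta_k=\partial_by_k$, $v_k=\delta_k-\delta_{k-1}$ and $\Gamma=\mathcal J^{-1}$. Sums below run over $0<k<n$ unless indicated otherwise.

Summation by parts gives $q'=\sum_{k=1}^nv_k^2+\sum\phi_k'\delta_k^2$, and $\delta$ minimises this quadratic form among sequences with the same endpoints. Together with $w=1/\det\mathcal J$, this yields
\[
w'/w=-\sum\Gamma_{kk}\,\phi_k''\,\delta_k,\qquad q''=\sum\phi_k''\,\delta_k^3,
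\]
and therefore
\begin{equation}\label{eq:A1}
|w'/w|\le2\sum\frac{\Gamma_{kk}}{\ell_k}\,\phi_k'\delta_k,\qquad|q''|\le2\sum\frac{\delta_k}{\ell_k}\,\phi_k'\delta_k^2 .
\end{equation}
From $\phi_k'\delta_k=v_{k+1}-v_k$ we obtain
\begin{equation}\label{eq:A2}
\sum\phi_k'\delta_k^2\le\sum\phi_k'\delta_k\le q'\le1,\qquad\sum(n-k)\,\phi_k'\delta_k\le1 .
\end{equation}

Put $\omega_k=\delta_k/v_{k+1}$. Then $\omega_0=0$ and
\begin{equation}\label{eq:A3}
\frac1{\omega_k}=\phi_k'+\frac1{1+\omega_{k-1}} .
\end{equation}
The $k$-th column $(g_i)$ of $\Gamma$, extended by $g_0=g_n=0$, is a positive multiple of $\delta$ on $[0,k]$, and is convex and decreasing on $[k,n]$. Its equation at $k$ reads $g_k/\omega_k+(g_k-g_{k+1})=1$, and $g_k-g_{k+1}\ge g_k/(n-k)$. Hence
\[
\Gamma_{kk}\le\min(\omega_k,\,n-k).
\]

For (i), equation \eqref{eq:A3} gives $\omega_k\le\ell_k^2/\tau_*$. So $\Gamma_{kk}\le\sqrt{\omega_k(n-k)}\le C\ell_k(n-k)$ and $\delta_k\le\min(1,\omega_k)\le C\ell_k$. Now use \eqref{eq:A1} and \eqref{eq:A2}.

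For (ii), choose $K$ with $\tau_*K^2\ge1+K$. We show by induction that $\omega_k\le KV\ell_k$. Since the speeds are at most $V$, the inductive hypothesis gives $\omega_{k-1}\le KV(\ell_k+V)$, and this also holds for $k=1$. Therefore
\[
\frac1{KV\ell_k}-\frac1{1+\omega_{k-1}}\le\frac{1+KV^2}{K^2V^2\ell_k^2}\le\frac{\tau_*}{\ell_k^2}\le\phi_k',
\]
and \eqref{eq:A3} completes the induction. Thus $\Gamma_{kk}\le KV\ell_k$ and $\delta_k=\omega_kv_{k+1}\le KV\ell_kq'$. Again \eqref{eq:A1} and \eqref{eq:A2} give the claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:size}]
Call $(s,s+N)$, with $N\ge2$, a positive \emph{excursion} if $y_k>R$ for $s<k<s+N$ and $y_s,y_{s+N}\le R$. Negative excursions are defined and treated symmetrically. Inside a positive excursion,
\[
0<-\Delta y_k\le\frac{\tau}{y_k-R}.
\]
The function $h(x)=2\sqrt\tau\,x\sqrt{\log(eN/x)}$ is increasing and concave on $[0,N]$, and satisfies $-h''\ge2\tau/h$. Integrating against the triangular kernel over $[i-1,i]$ gives $-\Delta h(i)\ge\tau/h(i)$ for $0<i<N$. It follows that $y_{s+i}-R-h(i)$ cannot have a positive interior maximum. By this and reversal,
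\begin{equation}\label{eq:A4}
y_{s+i}\le R+\min\bigl(h(i),\,h(N-i)\bigr)\le R+2\sqrt\tau\,N .
\end{equation}

(i) Every time with $|y_k|>R$ lies inside an excursion. The expression for $h(i)$ increases with both $i$ and $N$, so \eqref{eq:A4} gives the bound on $|y_k|$. It also bounds the first and last interior points of each excursion by $C\sqrt{\log(en)}$. This bounds every step whose endpoints are not both inside one excursion. The remaining velocities lie between the entry and exit velocities of their excursion, by concavity or convexity.

(ii) Since $t$ is a break, every time $k\le t$ with $|y_k|>R$ lies inside an excursion ending by time $t+1$. The truncation of $y$ to $[-R,R]$ has total variation at most $2Rt$ on $[0,t]$. On an excursion of length $N$, the sequence $\max(\pm y_k-R,0)$ is unimodal, so its variation is at most $4\sqrt\tau N$ by \eqref{eq:A4}. These lengths add up to at most $2t$.

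(iii) Put $x_k=y_k-\xi_d$. On $[m^-,m^+]$ this sequence is positive, and $-\Delta x_k\ge\tau_*/x_k$. By concavity, $u_m\le2x_m/m$, and $x_k\le2kx_m/m$ for $m\le k\le m^+$. With $k_1=\lfloor m^+/2\rfloor$, concavity also gives
\[
u_{k_1+1}\ge-\frac{x_{k_1}}{m^+-k_1}\ge-\frac{2x_m}m .
\]
Hence
\[
\frac{4x_m}m\ge u_m-u_{k_1+1}\ge\sum_{k=m}^{k_1}\frac{\tau_*}{x_k}\ge\frac{\tau_*m}{2x_m}\log\frac{m^+}{2m}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{A1} J.~Aaronson, Ergodic theory for inner functions of the upper half plane, \emph{Ann. Inst. H. Poincar\'e B} 14 (1978), 233--253.

\bibitem{A2} J.~Aaronson, \emph{An Introduction to Infinite Ergodic Theory}, Math. Surveys Monogr. 50, Amer. Math. Soc., 1997.

\bibitem{A3} J.~Aaronson, Dual mixing and quasi-mixing of inner function restrictions, arXiv:2609.00217.

\bibitem{AW} R.~Adler and B.~Weiss, The ergodic infinite measure preserving transformation of Boole, \emph{Israel J. Math.} 16 (1973), 263--278.

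\bibitem{AA} S.~Aubry and G.~Abramovici, Chaotic trajectories in the standard map. The concept of anti-integrability, \emph{Physica D} 43 (1990), 199--219.

\bibitem{C} D.~N.~Clark, One dimensional perturbations of restricted shifts, \emph{J. Analyse Math.} 25 (1972), 169--191.

\bibitem{D} R.~L.~Devaney, The baker transformation and a mapping associated to the restricted three body problem, \emph{Comm. Math. Phys.} 80 (1981), 465--476.

\bibitem{G} S.~Gou\"ezel, Correlation asymptotics from large deviations in dynamical systems with infinite measure, \emph{Colloq. Math.} 125 (2011), 193--212.

\bibitem{He} M.~H\'enon, \emph{Generating Families in the Restricted Three-Body Problem II}, Springer, 2001.

\bibitem{Ho} E.~Hopf, \emph{Ergodentheorie}, Springer, 1937.

\bibitem{K} K.~Krickeberg, Strong mixing properties of Markov chains with infinite invariant measure, \emph{Proc. Fifth Berkeley Sympos. Math. Statist. Probab.}, vol.~II, part~2 (1967), 431--446.

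\bibitem{LM} B.~Leal and S.~Mu\~noz, H\'enon--Devaney like maps, \emph{Nonlinearity} 34 (2021).

\bibitem{Le} F.~Lenarduzzi, Recoding the classic H\'enon--Devaney map, arXiv:1912.06293.

\bibitem{Lt} G.~Letac, Which functions preserve Cauchy laws?, \emph{Proc. Amer. Math. Soc.} 67 (1977), 277--286.

\bibitem{Me} I.~Melbourne, Mixing for invertible dynamical systems with infinite measure, \emph{Stoch. Dyn.} 15 (2015).

\bibitem{MT} I.~Melbourne and D.~Terhesiu, Operator renewal theory and mixing rates for dynamical systems with infinite measure, \emph{Invent. Math.} 189 (2012), 61--110.

\bibitem{Pe} F.~P\`ene, Mixing and decorrelation in infinite measure: the case of the periodic Sinai billiard, \emph{Ann. Inst. H. Poincar\'e Probab. Stat.} 55 (2019), 378--411.

\bibitem{PS} E.~Pujals and M.~Shub, Dynamics of two-dimensional Blaschke products, \emph{Ergodic Theory Dynam. Systems} 28 (2008), 575--585.

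\bibitem{Sh} E.~Shchetka, Mixing rates for analytic observables: toral endomorphisms and Anosov Blaschke deformations, arXiv:2610.19019.

\bibitem{SBJ} J.~Slipantschuk, O.~F.~Bandtlow and W.~Just, Resonances for rational Anosov maps on the torus, arXiv:2211.05925.

\bibitem{SV} D.~Sz\'asz and T.~Varj\'u, Limit laws and recurrence for the planar Lorentz process with infinite horizon, \emph{J. Stat. Phys.} 129 (2007), 59--80.

\bibitem{Th} M.~Thaler, The asymptotics of the Perron--Frobenius operator of a class of interval maps preserving infinite measures, \emph{Studia Math.} 143 (2000), 103--119.

\end{thebibliography}

\end{document}
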